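\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cX}{\mathcal X}
\newcommand{\cE}{\mathcal E}
\newcommand{\pt}{[\mathrm{pt}]}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\per}{\operatorname{per}}

\title{Higher genus curves and the Gamma conjectures for Calabi--Yau $3$-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a Calabi--Yau threefold and $p>3$ a prime. We show that the Frobenius intertwiner on the quantum cohomology of $X$, including its $p$-adic Gamma class term, is the limit of the genus $g$ Gromov--Witten potentials as $g$ tends to zero $p$-adically. Given a genus zero mirror of $X$, we prove that this intertwiner is, up to sign, the crystalline Frobenius of the mirror exactly when the higher genus potentials are modular modulo powers of $p$. Consequently, the finite generation conjecture of Bershadsky--Cecotti--Ooguri--Vafa implies the $p$-adic Gamma conjecture for the mirror pair. It also implies the complex Gamma conjecture, provided that $\zeta_p(3)\ne0$ for one prime of good reduction.
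\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Gamma classes}
The periods of the mirror of a Calabi--Yau threefold $X$ contain the constant $\chi(X)\zeta(3)$. This was discovered for the quintic in \cite{CDGP}. Iritani \cite{Iri09} and Katzarkov--Kontsevich--Pantev \cite{KKP} attributed it to the Gamma class of $X$ and conjectured that it occurs in general. Candelas--de la Ossa--van Straten \cite{CDvS} predicted that $\chi(X)\zeta_p(3)$ occurs in the same way in the crystalline Frobenius. These predictions have been verified by computing in explicit families: see \cite{Iri11,AGIS} for complex periods and \cite{Sha,BV} for Frobenius matrices. We derive them instead from a structural property of curve counts in high genus.

Let $X$ be a closed, simply connected symplectic $6$-manifold with $c_1=0$ and integral symplectic class. Write $N_{g,\beta}$ for its Gromov--Witten invariants, and put
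\[
G=\sum_{\beta\neq0}N_{0,\beta}q^\beta,\qquad F_g=\sum_{\beta}N_{g,\beta}q^\beta\quad(g\ge2).
\]
The second sum includes the constant maps. Following ideas of \cite{KSV}, Bai--Lee--Pomerleano \cite{BLP} construct a Frobenius intertwiner $\Phi_\zeta$ for the quantum connection from the series
\[
\eta_\zeta=\zeta+p^{-3}G(q^p)-G(q),\qquad \zeta\in\Q_p .
\]
The $p$-adic Gamma class corresponds to $\zeta=\frac12\chi(X)\zeta_p(3)$. For this value we write $\eta$ and $\Phi$. As they observe, every $\zeta\in\Z_p$ gives a Fontaine--Laffaille module, and they ask for the geometric origin of the preferred one. Our first result finds it in the Gromov--Witten theory of $X$. Let $B_n$ be the Bernoulli numbers, and set
\[
b_g=\frac{(-1)^{g-1}B_{2g}}{2g\,(2g-2)!}.
\]

\begin{thm}\label{thm:limit}
Let $p>3$, $k\ge0$ and $g\geq2$, and suppose that $(p-1)p^k$ divides $2g$. Then $F_g/b_g$ has $p$-integral coefficients, and
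\[
F_g/b_g\equiv-\eta\pmod{p^{k+1}}.
\]
\end{thm}

\subsection{Mirror symmetry}
Now let $X$ be projective, and assume that the classes with $N_{0,\beta}\neq0$ span $H_2(X;\Q)$. A \emph{mirror} of $X$ is a family $\cY\to S$ of Calabi--Yau threefolds over $\Z[1/m]$ whose Gauss--Manin connection is identified, near a boundary point, with the quantum connection (Definition \ref{def:mirror}). This is a genus zero condition on de Rham cohomology. It does not mention Betti cohomology or the Frobenius. We compare three further properties of a mirror.

\begin{itemize}
\item \emph{The $p$-adic Gamma conjecture}: the crystalline Frobenius $\Phi_\cris$ of $\cY$ equals $\pm\Phi$. The sign accounts for quadratic twists.
\item \emph{The complex Gamma conjecture}: the limit of the Betti cohomology $H^3(\cY_s;\Q)$ is a scalar multiple of
\begin{equation}\label{eq:gamma}
\widehat\Gamma\cup\bigoplus_k(2\pi i)^kH^{2k}(X;\Q),\qquad \widehat\Gamma=1-\zeta(2)c_2(X)-\zeta(3)c_3(X).
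\end{equation}
\item \emph{Finite generation} \cite{BCOV,YY,AL}: $F_g$ is quasimodular of weight $2g-2$. That is, if $\varpi$ is the holomorphic period, then $\varpi^{2-2g}F_g$ is a rational expression in functions on $S$ and the propagators (Definition \ref{def:quasi}).
\end{itemize}
In \S\ref{sec:mirror} we define \emph{good} and \emph{very good} primes. All but finitely many primes are very good. The main result is the following.

\begin{thm}\label{thm:main}
Let $\cY$ be a mirror of $X$. Suppose that $F_g$ is quasimodular of weight $2g-2$ for all sufficiently large $g$.
\begin{enumerate}
\item The $p$-adic Gamma conjecture holds at every good prime.
\item If $\zeta_p(3)\ne0$ for at least one very good prime $p$, the complex Gamma conjecture holds.
\end{enumerate}
\end{thm}

One has $\zeta_p(3)\equiv B_{p-3}/3\pmod p$. So $\zeta_p(3)\ne0$ for all regular $p>3$, and for all $3<p<10^9$ with at most two exceptions \cite{MR}. Finite generation is known for the quintic \cite{CGL,GJR}. There Theorem \ref{thm:main} recovers the constants of \cite{CDGP,Sha} without evaluating a period or a Frobenius matrix of the mirror quintic.

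Only a small part of finite generation is used, and this part is also necessary.

\begin{thm}\label{thm:equiv}
Let $\cY$ be a mirror of $X$ and let $p$ be a good prime. The following are equivalent.
\begin{enumerate}
\item[(a)] The $p$-adic Gamma conjecture holds.
\item[(b)] Whenever $(p-1)p^k$ divides $2g$, the series $\varpi^{2-2g}F_g/b_g$ is congruent modulo $p^{k+1}$ to a rational function on $S$.
\item[(c)] The congruence in \textup{(b)} holds for a sequence of pairs $(k,g)$ with $k\to\infty$.
\end{enumerate}
If $p$ is very good, these statements follow from the complex Gamma conjecture, and they imply it when $\zeta_p(3)\neq0$.
\end{thm}

Thus every known case of the complex Gamma conjecture for a mirror in our sense yields the crystalline statement at almost all primes, together with a mirror symmetry congruence in unbounded genus.

\subsection{Proof method: Serre's argument and the Weil conjectures}
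Theorem \ref{thm:limit} combines Gopakumar--Vafa integrality \cite{IP} with the formula for constant maps \cite{FP}. The constant maps contribute $\zeta(3-2g)$, and the formal resemblance to the genus zero term $\zeta(3)$ goes back to \cite{GV,MM}. We make this resemblance a $p$-adic limit. The pole of $B_{2g}/2g$ suppresses all Gopakumar--Vafa invariants of positive genus.

For Theorem \ref{thm:main}(1) we adapt Serre's principle \cite{Ser} that the constant term of a $p$-adic modular form of nonzero weight is determined by the other coefficients. The crystalline Frobenius has the form $\pm\Phi_{\zeta'}$, and $\eta_{\zeta'}$ is a $p$-adic modular form of weight $-2$ on $S$. Finite generation makes $\eta$ a limit of forms of weight $2g-2\to-2$. The difference is then a constant of weight $-2$. If it were nonzero, Frobenius would have an eigenvalue $\pm1$ on $H^3$ of a smooth projective threefold over a finite field.

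To pass to complex periods we show that the limit of $H^3$ is a mixed Artin--Tate motive, so that both constants are regulators of one element of $K_5(\Q)\otimes\Q$. This motivic explanation was proposed by Kim--Yang \cite{KY}, and Vologodsky \cite{Vol} had used limit motives to study canonical coordinates. The geometric input is a version for zero-cycles of the collapsing theorem of de Fernex--Koll\'ar--Xu \cite{dFKX}.

\subsection{Outlook}
We do not prove finite generation, so Theorem \ref{thm:main} is an implication between conjectures for general $X$. Nor do we prove the conjecture of \cite{BLP} that the cyclic open-closed map intertwines the cyclotomic Frobenius with $\Phi$. Our results suggest a route to it in dimension three. Under homological mirror symmetry that conjecture should become statement (a). Finite generation should in turn follow from the expected equality between Gromov--Witten invariants and Costello's categorical invariants \cite{Cos}.

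\subsection{Organization of the paper}
Section \ref{sec:gw} proves Theorem \ref{thm:limit}. Section \ref{sec:mirror} introduces $p$-adic modular forms on the mirror and proves the $p$-adic assertions of Theorems \ref{thm:main} and \ref{thm:equiv}. Section \ref{sec:motive} treats the limit motive and the complex assertions.

\section{The Frobenius intertwiner from higher genus curves}\label{sec:gw}

In this section we recall the intertwiners $\Phi_\zeta$ and prove Theorem \ref{thm:limit}. Homology and cohomology are taken modulo torsion.

\subsection{The quantum connection}
Choose a basis $e_1,\dots,e_r$ of $H^2(X;\Z)$, with dual basis $L_1,\dots,L_r$ of $H^4(X;\Z)$. Put $q^\beta=\prod q_i^{e_i\cdot\beta}$ and $\theta_i=q_i\partial_{q_i}$. Let $\cH$ be the even cohomology with Novikov coefficients. We set the equivariant parameter of \cite{BLP} equal to $1$, so that $\nabla_k=\theta_k+e_k\star$. Explicitly,
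\[
\nabla_k1=e_k,\qquad \nabla_ke_i=e_k\cup e_i+\sum_j\theta_i\theta_j\theta_kG\;L_j,\qquad \nabla_kL_i=\delta_{ik}\pt,\qquad\nabla_k\pt=0 .
\]
Write
\[
V^j=H^{6-2j},\qquad \Fil^j=\bigoplus_{i\ge j}V^i,\qquad W_j=\bigoplus_{i\le j}V^i .
\]
The pairing $(x,y)=\int_Xx^*\cup y$, where $x^*=(-1)^{\deg x/2}x$, is flat.

For a series $f$, let $C(f)$ be the unipotent operator that fixes $L_j$ and $\pt$ and satisfies
\[
C(f)1=1+\sum_j\theta_jf\,L_j-2f\pt,\qquad C(f)e_i=e_i+\sum_j\theta_i\theta_jf\,L_j-\theta_if\,\pt .
\]
Then $C(f+f')=C(f)C(f')$, and $\Pi=C(-G)$ satisfies $\nabla_k\circ\Pi=\Pi\circ(\theta_k+e_k\cup)$. Let $P$ act on $V^j$ by $p^j$, and let $F$ be the Frobenius lift $q_i\mapsto q_i^p$. The intertwiner of \cite[\S3.3]{BLP} is the horizontal map
\begin{equation}\label{eq:Phi}
\Phi_\zeta=C(\eta_\zeta)P:F^*\cH\to\cH,\qquad \Phi_\zeta|_{q=0}=(1-2\zeta\pt)\cup P .
\end{equation}

\subsection{Proof of Theorem \ref{thm:limit}}
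By \cite{IP}, there are integers $n_{h,\beta}$ with
\begin{equation}\label{eq:GV}
\sum_{g\geq0}\sum_{\beta\ne0}N_{g,\beta}\lambda^{2g-2}q^\beta=\sum_{h\geq0}\sum_{\beta\neq0}n_{h,\beta}\sum_{d\ge1}\frac1d\Big(2\sin\frac{d\lambda}2\Big)^{2h-2}q^{d\beta}.
\end{equation}
In particular $G=\sum n_{0,\beta}d^{-3}q^{d\beta}$, and hence
\begin{equation}\label{eq:eta}
-\eta=-\tfrac12\chi(X)\zeta_p(3)+\sum_\beta n_{0,\beta}\sum_{p\nmid d}d^{-3}q^{d\beta}.
\end{equation}

Fix $g\ge2$ and take the coefficient of $\lambda^{2g-2}$ in $(2\sin\frac\lambda2)^{2h-2}$. For $h=0$ it is $b_g$, and for $h=1$ it is zero. For $h\ge2$ it lies in $\Z/(2g-2)!$, because the function is an integral combination of the $\cos j\lambda$, and it vanishes when $h>g$. The constant maps contribute \cite{FP}
\[
N_{g,0}=(-1)^g\frac{\chi(X)}2\,\frac{|B_{2g}|}{2g}\,\frac{|B_{2g-2}|}{2g-2}\,\frac1{(2g-2)!}=-\frac{\chi(X)}2\,b_g\,\zeta(3-2g).
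\]
Therefore
\begin{equation}\label{eq:Fg}
\frac{F_g}{b_g}=-\tfrac12\chi(X)\zeta(3-2g)+\sum_\beta n_{0,\beta}\sum_{d\ge1}d^{2g-3}q^{d\beta}+\frac{2g}{B_{2g}}R_g,
\end{equation}
where $R_g$ has integer coefficients.

Suppose now that $(p-1)p^k\mid2g$, so that $2g-3\ge k+1$. We reduce the three terms of \eqref{eq:Fg} modulo $p^{k+1}$. Since $p-1$ does not divide $2g-2$, Kummer's congruences give $\zeta(3-2g)\equiv\zeta_p(3)$. Next, $d^{2g-3}\equiv d^{-3}$ if $p\nmid d$, and $d^{2g-3}\equiv0$ otherwise. Finally, $B_{2g}$ has valuation $-1$ by the von Staudt--Clausen theorem, so the last term vanishes. The result is \eqref{eq:eta}. \qed

\section{$p$-adic modular forms on the mirror}\label{sec:mirror}

In this section we prove Theorem \ref{thm:main}(1) and the equivalence of (a), (b) and (c) in Theorem \ref{thm:equiv}. From now on $X$ is projective, the classes with $N_{0,\beta}\ne0$ span $H_2(X;\Q)$, and $e_1,\dots,e_r$ are chosen to be ample. By hard Lefschetz, $H^2$ generates the ring $H^{even}(X;\Q)$. We take $\cH$ with coefficients in
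\[
\Lambda=\Z[1/m][[q_1,\dots,q_r]][1/q_1\cdots q_r].
\]

\subsection{Mirror families}

\begin{defn}\label{def:mirror}
A \emph{mirror} of $X$ consists of the following data.
\begin{enumerate}
\item A connected smooth affine $\Z[1/m]$-scheme with \'etale coordinates $z_1,\dots,z_r$, whose common zero locus is a section $0$. We write $S=\operatorname{Spec}A$ for the open set $z_1\cdots z_r\neq0$.
\item A smooth projective family $\cY\to S$ of geometrically connected threefolds, with $h^{1,0}=h^{2,0}=0$ in characteristic zero, and a nowhere vanishing relative $3$-form $\Omega$.
\item Power series $z_i=q_i(1+O(q))$ over $\Z[1/m]$. They define an embedding $A\subset\Lambda$.
\item An isomorphism $\Lambda\otimes_AH^3_{dR}(\cY/S)\cong\cH$ that matches the connections, the Hodge filtration with $\Fil^\bullet$, and the pairings up to a constant unit.
\end{enumerate}
The \emph{holomorphic period} $\varpi\in\Lambda^\times$ is defined by $\Omega=\varpi\cdot1$.
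\end{defn}

Let $K$ be the fraction field of $A$. The degree grading of $\cH$ is a splitting of the Hodge filtration that is usually transcendental over $K$. Its coordinates are the propagators.

\begin{defn}\label{def:quasi}
Let $Q\subset\operatorname{Frac}\Lambda$ be the field generated over $K$ by the matrix entries of the projectors onto the $V^j$, in a $K$-basis of $H^3_{dR}$. The elements of $\varpi^wQ$ are called \emph{quasimodular of weight $w$}.
\end{defn}

The derivatives of the projectors are their commutators with the Kodaira--Spencer map, so $Q$ is a differential field. The frames $\pt$ of $W_0$ and $e_i$ of $W_2/W_1$ are horizontal. Hence, for $r=1$, the field $Q$ contains the logarithmic derivatives of $\varpi$ and of $d\log q/dz$, and so it contains the generators of \cite{YY}.

A prime $p>3$ is \emph{good} if $p\nmid m$ and $H_2(X;\Q)$ is spanned by classes $\beta$ that are not divisible by $p$ and have $N_{0,\beta}\in\Z_p^\times$. Next, restrict $\cY$ to the curve $z_1=\dots=z_r$ through $0$. After adjoining a suitable root $t$ of $z_1$, this family has a projective strictly semistable model over $\Q$ near $t=0$. A good prime is \emph{very good} if this model extends to such a model over $\Z_{(p)}$. Fix a good prime $p$.

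\subsection{The crystalline Frobenius}
Crystalline cohomology gives a horizontal map $\Phi_\cris:F^*\cH\to\cH$ over $\widehat\Lambda[1/p]$, where $\widehat\Lambda$ is the $p$-adic completion. It multiplies the pairing by $p^3$.

\begin{lemma}\label{lem:shape}
There are $\epsilon=\pm1$ and $\zeta'\in\Q_p$ with $\Phi_\cris=\epsilon\,\Phi_{\zeta'}$.
\end{lemma}

\begin{proof}
Let $B$ be the composite of $\Phi_\cris$ with the inverse of $\Phi_{\zeta}$ for $\zeta=0$. This is a horizontal automorphism of $\cH$ whose entries are Laurent series with bounded coefficients. Its components $B_d$ of cohomological degree $d$ satisfy $\theta_kB_d=[B_{d-2},e_k\star]$. By induction on $d$, the entries of $B$ are power series, and they are determined by $B(0)$.

The operator $B(0)$ commutes with each $e_k\cup$. So it is the cup product with a class $b$, and $B=\Pi b\,\Pi^{-1}$. Compatibility with the pairing gives $b^*b=1$. Hence
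\[
b=\epsilon\exp(\alpha-2\zeta'\pt),\qquad\alpha\in H^2(X;\Q_p),\quad\zeta'\in\Q_p.
\]
The operator $\log(\epsilon B)=\Pi(\alpha-2\zeta'\pt)\Pi^{-1}$ is a polynomial in $B$, so it has bounded coefficients. Its entry from $1$ to $\pt$ is
\[
-2\zeta'+2\sum_\beta(\alpha\cdot\beta)N_{0,\beta}q^\beta .
\]
Let $\beta$ be a class as in the definition of a good prime. By \eqref{eq:GV},
\[
N_{0,p^k\beta}\in p^{-3k}(N_{0,\beta}+p^3\Z_p).
\]
So the coefficient of $q^{p^k\beta}$ has valuation $v_p(\alpha\cdot\beta)-2k$. Boundedness forces $\alpha\cdot\beta=0$. Therefore $\alpha=0$ and $B=\epsilon\,C(\zeta')$.
\end{proof}

\subsection{Modular forms of weight $-2$}
Let $\cO'$ be the completion of the local ring of $\Lambda$ at $(p)$. Let $\cO\subset\cO'$ be the completion of the local ring $A_{(p)}$ of $A$ at $A\cap p\Lambda$. Both are complete discrete valuation rings with uniformizer $p$, so $\cO$ is closed in $\cO'$. Put $E=\cO[1/p]$, so that $E\cap\cO'=\cO$. We think of $\varpi^wE$ as the space of meromorphic $p$-adic modular forms of weight $w$. In Theorem \ref{thm:equiv}, a rational function means an element of $A_{(p)}$, and congruences are taken in $\cO'$.

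The $z_i$ form a $p$-basis of both residue fields. So a Frobenius lift on either ring, or on its reduction modulo $p^n$, is specified by arbitrary lifts of the $z_i^p$. In particular every lift on $\cO$ extends uniquely to $\cO'$. The space $H^3_{dR}\otimes_AE$ is an $E$-structure on $\cH\otimes\cO'[1/p]$. The phrase ``defined over $E$'' refers to this structure.

\begin{prop}\label{prop:modular}
The following hold.
\begin{enumerate}
\item The subspaces $V^j$ are defined over $E$. In particular $Q\subset E$.
\item The lift $F$ preserves $\cO$.
\item $F(\varpi)/\varpi\in\cO^\times$ and $\varpi^2\eta_{\zeta'}\in E$.
\item $\varpi^2\notin E$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\phi$ be any Frobenius lift on $\cO$. Write $\phi(q_i)=q_i^p\exp(v_i)$ with $v_i\in p\cO'$. The crystalline Frobenius $\Phi_\phi$ for this lift is defined over $E$. It is given by Taylor's formula
\begin{equation}\label{eq:taylor}
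\Phi_\phi(\phi^*s)=\sum_I\frac{v^I}{I!}\,\Phi_\cris(F^*\nabla^Is).
\end{equation}

(1) The operators $\nabla_k$ send the basis of $V^j$ into $V^{j-1}$. By \eqref{eq:Phi}, Lemma \ref{lem:shape} and \eqref{eq:taylor}, the map $\Phi_\phi$ preserves $W_\bullet$ and acts on the basis of $W_j/W_{j-1}$ by $\epsilon p^j$. Thus $W_\bullet$ is the slope filtration over $\cO'[1/p]$. The slope filtration exists over $E$ and is unique \cite[Theorem 14.4.15]{Ked}. So $W_\bullet$ is defined over $E$, and hence so is $V^j=\Fil^j\cap W_j$.

(2) Suppose that all $v_i$ lie in $p^n\cO'$, with $n\ge1$. By \eqref{eq:taylor}, the $V^2$-component of $\Phi_\phi(\phi^*\Omega)$ is $\epsilon p^2\phi(\varpi)\sum v_ie_i$. This is the image of $\sum v_i\,\phi^*(\varpi e_i)$ under the isomorphism $\phi^*V^2\to V^2$ induced by $\Phi_\phi$ on $W_2/W_1$. So $\sum v_i\,\phi^*(\varpi e_i)$ is defined over $E$.

Let $\kappa_j$ be the $V^2$-component of $\nabla_{\partial/\partial z_j}\Omega$. The $\kappa_j$ form a basis of $V^2$ defined over $E$, and $\varpi e_i=\sum_j\theta_i(z_j)\kappa_j$. It follows that $\sum_iv_i\,\phi(\theta_iz_j)\in\cO$ for each $j$. Taylor's formula gives
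\[
F(z_j)\equiv\phi(z_j)-\sum_iv_i\,\phi(\theta_iz_j)\pmod{p^{n+1}} .
\]
The right-hand side lies in $\cO$, so it defines a lift on $\cO$ that agrees with $F$ modulo $p^{n+1}$. By induction on $n$ and closedness, $F(z_j)\in\cO$.

(3) By (2), $\Phi_\cris$ is defined over $E$. The vector $\Omega^\vee=\varpi^{-1}\pt\in V^0$ pairs to $1$ with $\Omega$, so it is defined over $E$. Put $u=\epsilon F(\varpi)/\varpi$. By \eqref{eq:Phi}, the components of $\Phi_\cris(F^*\Omega)$ in $V^3$ and $V^0$ are
\[
p^3u\,\Omega\qquad\text{and}\qquad-2p^3u\,\varpi^2\eta_{\zeta'}\,\Omega^\vee .
\]
Both are defined over $E$, which proves (3).

(4) Let $U$ be a dense open subset of the component of $S_{\mathbb F_p}$ under consideration, on which the Newton polygon is constant. The line $V^0$ is the generic fibre of the unit root subcrystal on $U$ \cite[\S2]{Kat79}. This subcrystal corresponds to a character $\rho:\pi_1(U)\to\Z_p^\times$.

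If $\varpi^2\in E$, then $\pt\otimes\pt=\varpi^2\,\Omega^\vee\otimes\Omega^\vee$ is a Frobenius invariant generator of $V^0\otimes V^0$ over $E$. So $\rho^2$ is trivial on the Galois group of the function field of $U$, which surjects onto $\pi_1(U)$. At a closed point $x$ with $p^f$ elements in its residue field, the $p^f$-Frobenius on $H^3_\cris(\cY_x)$ then has an eigenvalue $\pm1$. But all its eigenvalues have absolute value $p^{3f/2}$ \cite{KM74}, a contradiction.
\end{proof}

\subsection{Proof of the $p$-adic statements}
We have $F(\varpi)/\varpi\equiv\varpi^{p-1}\pmod p$. By Proposition \ref{prop:modular}(3), it follows that
\begin{equation}\label{eq:hasse}
\varpi^{2g}\in\cO^\times\cdot(1+p^{k+1}\cO')\qquad\text{whenever }(p-1)p^k\mid2g .
\end{equation}
For such $k$ and $g$, Theorem \ref{thm:limit} gives
\begin{equation}\label{eq:cong}
\varpi^{2g}\cdot\big(\varpi^{2-2g}F_g/b_g\big)\equiv-\varpi^2\eta\pmod{p^{k+1}} .
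\end{equation}

\emph{(a) implies (b).} If $\eta=\eta_{\zeta'}$, then $\varpi^2\eta\in E\cap\cO'=\cO$. By \eqref{eq:hasse} and \eqref{eq:cong}, the series $\varpi^{2-2g}F_g/b_g$ is congruent to an element of $\cO$, and $A_{(p)}$ is dense in $\cO$.

\emph{(b) implies (c)} trivially.

\emph{(c) implies (a).} By \eqref{eq:hasse} and \eqref{eq:cong}, $\varpi^2\eta\in\cO+p^{k+1}\cO'$ for arbitrarily large $k$. Hence $\varpi^2\eta\in\cO$. Subtracting $\varpi^2\eta_{\zeta'}\in E$ gives
\[
\big(\tfrac12\chi(X)\zeta_p(3)-\zeta'\big)\varpi^2\in E .
\]
By Proposition \ref{prop:modular}(4) the constant vanishes, so $\Phi_\cris=\epsilon\,\Phi$.

\emph{Proof of Theorem \ref{thm:main}(1).} Take $2g=(p-1)p^k$ with $k$ large. The series $\varpi^{2-2g}F_g/b_g$ lies in $Q\subset E$ by hypothesis, and in $\cO'$ by Theorem \ref{thm:limit}. So it lies in $\cO$, and (c) holds. \qed

\section{The limit motive}\label{sec:motive}

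In this section we compare $\zeta'$ with the complex periods. We now write $\cY\to C$ for the semistable model over the curve with coordinate $t$, and $Y_0$ for its special fibre. Let $H_{\lim}$ be the logarithmic de Rham cohomology of $Y_0$ in degree $3$. It carries the limit mixed Hodge structure and the residue $N$. At each very good prime it also carries the log-crystalline Frobenius.

The restriction of $\cH$ to the curve has nilpotent residue, so it is the canonical extension. Thus $H_{\lim}=H^{even}(X;\Q)$, and $N$ is a positive multiple of $\sum e_i\cup$. By hard Lefschetz, $V^j$ has weight $2j$. So $H_{\lim}$ is Hodge--Tate, and its weight zero part is nonzero. Along the curve, $q_i=t^e(1+O(t))$ for some $e\geq1$. The lifts $q_i\mapsto q_i^p$ and $t\mapsto t^p$ therefore have the same leading terms, and the Frobenius of $H_{\lim}$ is the constant term of $\Phi_\cris$.

\subsection{Zero-cycles on the strata}
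Let $L$ be an algebraically closed field of characteristic zero. Let $\cX\to C_L$ be a $\Q$-factorial projective model with reduced special fibre $X_0$, such that $(\cX,X_0)$ is dlt. A \emph{stratum} is a connected component of an intersection of components of $X_0$. Strata are normal, they are the log canonical centres, and the pair has simple normal crossings at their generic points \cite[Theorem 4.16]{Kol}.

For a variety $W$, let $c(W)$ be $CH_0\otimes\Q$ of a smooth projective model. It is generated by the points of any dense smooth open subset. An inclusion of strata $V\subset W$ induces a map $c(V)\to c(W)$, because $W$ is smooth at the generic point of $V$. Alternating sums of these maps define a complex $c(\cX)=\bigoplus_Wc(W)$. The degree maps it onto the rational chain complex $d(\cX)$ of the dual complex.

\begin{lemma}\label{lem:cycles}
The map $c(\cY_L)\to d(\cY_L)$ is a quasi-isomorphism.
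\end{lemma}

\begin{proof}
Shrink $C$ around $t=0$. By \cite[Theorem 1.1]{Fuj1}, a sequence of flips and divisorial contractions leads from $\cY_L$ to a model $\cX_{\min}$ with relatively trivial canonical class. The pairs remain $\Q$-factorial and dlt. Following \cite{dFKX}, we show that each step $\cX\dashrightarrow\cX'$ preserves the homology of $c$ and of $d$.

Let $g:\cX\to T$ be the extremal contraction, with exceptional locus $\mathrm{Ex}$. Let $g':\cX'\to T$ be the flip, or the identity in the divisorial case. The strata of $\cX'$ are the strict transforms of the strata not contained in $\mathrm{Ex}$ \cite[Lemma 3.38]{KoM}. So $c(\cX')$ is a subcomplex of $c(\cX)$, and the quotient is supported on the strata in $\mathrm{Ex}$. The class $K_\cX$ is a combination of components of $X_0$, and $X_0$ is trivial on the contracted ray. Hence some component $D$ of $X_0$ is $g$-ample.

For every union $U$ of strata, the map $\cO_T\to g_*\cO_U$ is surjective \cite[Theorem 11.1]{Fuj2}. So $U\to g(U)$ has connected fibres. For a stratum $W$, the general fibre of $W\to g(W)$ underlies a dlt log Fano pair, and is therefore rationally connected \cite{Zha}. Thus $c(W)\cong c(g(W))$.

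Let $W\subset\mathrm{Ex}$ be a stratum not contained in $D$. Since $D$ is $g$-ample, $g(W)\subset g(D)$. The fibres of $W\cup D$ are connected, so $W^+=W\cap D$ maps onto $g(W)$. Its fibres are connected too, so $W^+$ is a single stratum. Moreover $c(W^+)\to c(W)$ is an isomorphism, since both groups map isomorphically to $c(g(W))$.

Conversely, let $V\subset D\cap\mathrm{Ex}$ be a stratum. An exceptional divisor is not $g$-ample, so $V\ne D$. Hence $V$ is a component of $W\cap D$ for a unique stratum $W\not\subset D$. We claim that $W\subset\mathrm{Ex}$. Otherwise $W$ has a strict transform $W'$. The strict transform $D'$ is negative on every curve contracted by $g'$, so it contains $g'^{-1}(g(V))$. Therefore the image of some component of $W'\cap D'$ contains $g(V)$. That component is the transform of a component $V_1\not\subset\mathrm{Ex}$ of $W\cap D$. Now $V_1$ is disjoint from $V$, and $g(V_1)\supset g(V)$. This contradicts the connectedness of the fibres of $W\cap D$.

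So $W\mapsto W^+$ pairs off the strata in $\mathrm{Ex}$, and $c(\cX)/c(\cX')$ is the cone of an isomorphism. The same holds for $d$.

It remains to treat $\cX_{\min}$. The weight zero part of $H_{\lim}$ is $H^3$ of the dual complex, so $\cX_{\min}$ has a zero-dimensional stratum. By \cite[Theorem 4.40]{Kol}, every stratum contains one. A stratum $W$ of positive dimension thus underlies a dlt log Calabi--Yau pair, and contains a stratum of codimension one. By induction on dimension, the latter is rationally connected. By \cite[Proposition 19]{KX}, it dominates the base of the maximal rationally connected fibration of $W$. So $W$ is rationally connected, and $c(\cX_{\min})=d(\cX_{\min})$.
\end{proof}

\subsection{The nearby motive}
Let $DM$ be the category of geometric motives over $\Q$ with rational coefficients, and let $h(T)$ be the cohomological motive of $T$. Let $\cE$ be the thick subcategory generated by the $h(T)$ with $T$ smooth and projective. Let $\cE_i$ be the subcategory generated by those with $\dim T\le i$. The Tate twists of $\cE_0$ generate the thick subcategory $DAT$ of Artin--Tate motives.

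Let $\mathcal Z\to C$ be a projective strictly semistable family of relative dimension $n$. Ayoub constructs a motive $\Psi_{\mathcal Z}\in DM$ and a map $\mathrm{sp}:h(Z_0)\to\Psi_{\mathcal Z}$, with the following properties.
\begin{enumerate}
\item[(N1)] $\Psi_{\mathcal Z}$ is a monoidal functor of the motive of the generic fibre. In particular $\Psi_{\mathcal Z}^\vee\cong\Psi_{\mathcal Z}(n)[2n]$ \cite[\S3.5]{Ayo1}.
\item[(N2)] The cone of $\mathrm{sp}$ lies in the thick subcategory generated by the $h(W)(-j)$, where $W$ is a stratum and $j\ge1$. This follows from purity and \cite[Th\'eor\`eme 3.3.44]{Ayo1}, which identifies the restriction of the nearby motive to a component with the direct image from its open stratum.
\item[(N3)] The Betti and $\ell$-adic realizations give the usual nearby cycles and specialization maps \cite{Ayo2,Ayo3}.
\end{enumerate}

\begin{prop}\label{prop:tate}
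The motive $\Psi=\Psi_\cY$ lies in $DAT$.
\end{prop}

\begin{proof}
\emph{Step 1.} Let $Y_0^{[\bullet]}$ be the semisimplicial scheme of strata, and let $M_0\in\cE_0$ be the motive of $\pi_0(Y_0^{[\bullet]})$. We claim that the cone of $M_0\to h(Y_0)$ lies in $\cE(-1)$.

By \cite[Proposition 8.1.1 and Theorem 3.3.1]{Bon}, it suffices to show that its weight complex is contractible modulo the morphisms that factor through Lefschetz twists of effective Chow motives. In this quotient category, $\Hom(h(W),h(T))=CH_0(W_{\Q(T)})\otimes\Q$ \cite{KS}. Apply $\Hom(-,h(T))$ to the weight complex. Up to a shift, the result is the Galois invariant part of the cone of $c(\cY_L)\to d(\cY_L)$, for $L=\overline{\Q(T)}$. It is acyclic by Lemma \ref{lem:cycles}. Since $T$ is arbitrary, the weight complex is contractible.

Together with (N2), this gives a triangle
\begin{equation}\label{eq:tri}
M_0\to\Psi\to M(-1),\qquad M\in\cE .
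\end{equation}

\emph{Step 2.} For $T$ smooth and projective, split off from $h(T)$ the Artin motive $h^0$, Murre's Picard motive $h^1$ \cite{Mur}, and the N\'eron--Severi part of $h^2$. Call the complement $r(T)$. It has no cohomology in degrees $0$ and $1$. The three summands lie in $\cE_1$. For every smooth projective $T'$, they account for all the units and the whole Picard group of $T'\times T$, after tensoring with $\Q$. So $h(T')\otimes r(T)$ has no motivic cohomology of weight one.

Let $\mathcal R$ be the thick subcategory generated by the $r(T)$. We have shown that
\begin{equation}\label{eq:orth}
\Hom(\cE^\vee(-1),\mathcal R)=0 .
\end{equation}
Poincar\'e duality gives $\cE_1\subset\cE^\vee(-1)$. So $\cE_1$ and $\mathcal R$ form a semiorthogonal decomposition of $\cE$. In particular there is a triangle $M_1\to M\to M_2$ with $M_1\in\cE_1$ and $M_2\in\mathcal R$.

The cohomology of $M_2$ has weights at least $2$. So the weight one part of $H^*(M_1)$ is the weight three part of $H^*(\Psi)$, up to a twist. This part vanishes. Indeed, by (N3) and the weight spectral sequence, $H^*(\Psi)$ has the same weights as the limit mixed Hodge structures. These weights are even in degree $3$ as noted above, and in the other degrees because $h^{1,0}=h^{2,0}=0$.

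By \cite{Org}, $\cE_1$ is equivalent to the bounded derived category of $1$-motives up to isogeny, and each of its objects is a sum of shifts of $1$-motives. Those occurring in $M_1$ have no abelian part. Hence $M_1\in DAT$.

\emph{Step 3.} Dualize \eqref{eq:tri} and use (N1). This gives a map $M^\vee(-2)[-6]\to\Psi$ with cone in $DAT$. By Step 2, the map $\Psi\to M_2(-1)$ also has cone in $DAT$. Their composite vanishes by \eqref{eq:orth}. In the Verdier quotient $DM/DAT$, both maps are isomorphisms and their composite is zero. So $\Psi\in DAT$.
\end{proof}

\subsection{Realizations}
We use two standard facts.

First, the cohomology of an object of $DM$ is a Nori motive. It therefore has Betti, de Rham and $p$-adic realizations with functorial comparison isomorphisms \cite{Bei,DN}.

Second, the Betti--de Rham realization embeds mixed Artin--Tate motives over $\Q$ fully faithfully into mixed Hodge structures with a rational de Rham structure, and the image is closed under subquotients. For Tate motives over number fields this is \cite[Proposition 2.14]{DG}. The general case follows by Galois descent.

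\begin{prop}\label{prop:real}
$H_{\lim}$ is the Betti--de Rham realization of a mixed Artin--Tate motive $\mathsf M$ over $\Q$. At every very good prime, $\mathsf M$ is crystalline and its Frobenius is that of $H_{\lim}$.
\end{prop}

\begin{proof}
We present $H_{\lim}$ as a quotient of the cohomology of a projective variety. Let $\mathcal D$ be the Hesse pencil $t(x_0^3+x_1^3+x_2^3)=x_0x_1x_2$, pulled back to $C$. Near $t=0$ it is a Tate curve with parameter $t^3(1+O(t))$. So its limit $H^1$ is $\Q(0)\oplus\Q(-1)$, both as a Betti--de Rham structure and as a Frobenius module \cite[Appendix 2]{Kat73}. Choose a corresponding de Rham basis $x,y$ with $Ny=x$.

Blowing up components of the special fibre of $\cY\times_C\mathcal D^3$ gives a strictly semistable family $\mathcal Z$ with the same generic fibre \cite{Har}. The construction is toroidal, so it works over $\Z_{(p)}$. Define
\[
\sigma:H^6(Z_0)\xrightarrow{\ \mathrm{sp}\ }H^6_{\lim}(\mathcal Z)\longrightarrow H_{\lim}\otimes H^1_{\lim}(\mathcal D)^{\otimes3}\longrightarrow H_{\lim},
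\]
using the K\"unneth projection and then the coefficient of $x^{\otimes3}$. For $v\in H_{\lim}$, the class
\[
\sum_{j=0}^3\frac{(-1)^j}{j!}\,N^jv\otimes x^{3-j}y^j
\]
is killed by $N$. Here the monomials denote symmetric tensors. By the local invariant cycle theorem, this class lies in the image of $\mathrm{sp}$. So $\sigma$ is a surjection of Betti--de Rham structures.

Let $p$ be very good. The strata of $Z_0$ are smooth and projective over $\Z_{(p)}$. Hence $H^6(Z_0)$ is crystalline, and its Frobenius module is the rigid cohomology of $Z_{0,\mathbb F_p}$, computed from the strata. There are Frobenius equivariant maps from this rigid cohomology to the rational crystalline cohomology \cite[\S1]{Ber}, and from there to the log-crystalline cohomology. Their composite is $\mathrm{sp}$. To see this, evaluate on the lift $Z_0\otimes\Z_p$. The map from its de Rham complex to its logarithmic de Rham complex factors, in the derived category, through the total de Rham complex of the strata. Thus $\sigma$ commutes with Frobenius.

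By (N1), $\Psi_{\mathcal Z}=\Psi_\cY\otimes\Psi_{\mathcal D}^{\otimes3}$. This lies in $DAT$ by Proposition \ref{prop:tate} and (N2). The image $\mathsf I$ of $H^6(Z_0)\to H^6(\Psi_{\mathcal Z})$ is therefore a mixed Artin--Tate motive. By (N3), $\sigma$ factors through the realization of $\mathsf I$. So $H_{\lim}$ is the realization of a quotient $\mathsf M$ of $\mathsf I$, and $\sigma$ comes from a surjection of Nori motives $H^6(Z_0)\to\mathsf M$. It follows that $\mathsf M$ is crystalline at $p$. The two Frobenius maps agree because both are induced from $H^6(Z_0)$.
\end{proof}

\subsection{Final proof}
We recall the periods of mixed Tate motives over $\Q$. An extension $\xi$ of $\Q(-j)$ by $\Q(0)$ has a graded de Rham basis $v_0,v_j$. Define $\per(\xi)$ by requiring $(2\pi i)^{-j}(v_j-\per(\xi)v_0)$ to be a rational Betti class. If $\xi$ is crystalline at $p$, define $\per_p(\xi)$ by $\varphi(v_j)=p^j(v_j-\per_p(\xi)v_0)$, where $\varphi$ is the Frobenius. By Borel's theorem, the extensions with $j\leq3$ are as follows \cite{DG}.
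\begin{itemize}
\item For $j=1$ they form $\Q^\times\otimes\Q$. The class $a$ is crystalline at $p$ exactly when it is a $p$-adic unit. One has $\per(a)=\log a$ and $\per_p(a)=(1-p^{-1})\log_pa$.
\item For $j=2$ they vanish.
\item For $j=3$ they form a line. It is spanned by the class $\xi_3$ of the trilogarithm at $1$, which occurs in the motivic path torsor of $\mathbb P^1\setminus\{0,1,\infty\}$. One has $\per(\xi_3)=\zeta(3)$. Also $\per_p(\xi_3)$ is $1-p^{-3}$ times Coleman's trilogarithm at $1$, which gives $\per_p(\xi_3)=\zeta_p(3)$ \cite{Col,CU}.
\end{itemize}

\begin{prop}\label{prop:c}
There are $c\in\Q$ and $\lambda\in\mathbb C^\times$ such that the Betti structure of $H_{\lim}$ is
\[
\lambda\,(1-c\,\zeta(3)\pt)\cup\bigoplus_k(2\pi i)^kH^{2k}(X;\Q),
\]
and such that $\zeta'=\frac12c\,\zeta_p(3)$ at every very good prime $p$.
\end{prop}

\begin{proof}
The residues $e_k\cup$ are morphisms $H_{\lim}\to H_{\lim}(-1)$ of Betti--de Rham structures. So they are morphisms of motives $\mathsf M\to\mathsf M(-1)$. They generate $H_{\lim}$ from the line $V^3$. Hence every weight graded piece of $\mathsf M$ is a sum of Tate twists of one Artin motive of rank one. After twisting by this character of order at most two, $\mathsf M$ is a mixed Tate motive. The twist scales the Betti structure by a constant and changes the Frobenius by a sign.

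Consider the action on $H_{\lim}$ of the unipotent radical of the motivic Galois group, formed with the de Rham fibre functor. It commutes with all the $e_k\cup$. So it is given by cup product with $\exp(x_1+x_2+x_3)$, where $x_j$ is an additive character of degree $j$ with values in $H^{2j}(X)$. Equivalently,
\[
x_j\in\operatorname{Ext}^1(\Q(-j),\Q(0))\otimes H^{2j}(X;\Q).
\]
Thus $x_1=\sum a_k\otimes e_k$, $x_2=0$ and $x_3=c\,\xi_3\otimes\pt$, for some $a_k\in\Q^\times\otimes\Q$ and $c\in\Q$.

The Betti structure and the Frobenius are tensor functorial. They differ from their split forms by elements of the unipotent radical; see \cite[\S2]{DG} and \cite{CU}. Up to the twist, they are therefore
\[
\exp\big(-\per(x_1+x_3)\big)\cup\bigoplus_k(2\pi i)^{k-3}H^{2k}(X;\Q)\qquad\text{and}\qquad\exp\big(-\per_p(x_1+x_3)\big)\cup P .
\]
By Lemma \ref{lem:shape}, the Frobenius is also $\pm(1-2\zeta'\pt)\cup P$. So $\log_pa_k=0$ for all $k$. A rational $p$-adic unit with vanishing logarithm is $\pm1$, so $x_1=0$. The comparison then gives $2\zeta'=c\,\zeta_p(3)$.
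\end{proof}

\begin{proof}[End of the proofs of Theorems \ref{thm:main} and \ref{thm:equiv}]
Since $\zeta(2)\in(2\pi i)^2\Q$, the term $c_2(X)$ does not affect the subspace \eqref{eq:gamma}. Since $\zeta(3)\notin(2\pi i)^3\Q$, Proposition \ref{prop:c} shows that the complex Gamma conjecture is equivalent to $c=\chi(X)$. At a very good prime, statement (a) is equivalent to
\[
\big(c-\chi(X)\big)\,\zeta_p(3)=0 .
\]
This proves the last sentence of Theorem \ref{thm:equiv}. Theorem \ref{thm:main}(2) follows from it and from Theorem \ref{thm:main}(1).
\end{proof}

\end{document}
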